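\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Cov}{\operatorname{Cov}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[The matrix Ansatz at finite time]{The matrix Ansatz at finite time and negative association in the exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The matrix Ansatz counts alternative tableaux and gives the stationary distribution of the partially asymmetric exclusion process. We show that the same matrices, stacked in layers, give the distribution at a finite time. This holds on $\Z$ from the step initial condition, and on a half-line fed by a reservoir. For a suitable choice of parameters the stack is a planar random surface with convex interactions, and we prove that the boundary increments of any such surface are negatively associated.

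It follows that these exclusion processes are negatively associated at all times, for every value of the asymmetry. This was known for the symmetric process. We also obtain strong log-concavity. Finally, we prove the FKG lattice condition for the stationary distribution on a segment when the current flows uphill.
\end{abstract}

\maketitle

\section{Introduction}

In the partially asymmetric simple exclusion process (PASEP), particles jump one site to the right at rate $1$ and one site to the left at rate $q\geq0$. Jumps to occupied sites are suppressed. We write $\eta_t(x)\in\{0,1\}$ for the occupation of site $x$ at time $t$, and we consider two versions:
\begin{itemize}
\item[(a)] the process on $\Z$ started from the \emph{step}, where exactly the sites $x\leq0$ are occupied;
\item[(b)] the process on $\{1,2,\dots\}$ started from the empty configuration, with a reservoir of density $\rho\in[0,1]$: particles enter at site $1$ at rate $\rho$ and leave from it at rate $q(1-\rho)$.
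\end{itemize}
In both cases $N_t(x)=\sum_{y>x}\eta_t(y)$ is finite.

\begin{defn}
Random variables $(Y_i)$ are \emph{negatively associated} if $\Cov(F,G)\leq0$ whenever $F$ and $G$ are increasing functions of disjoint sets of these variables. To apply \emph{external fields} to a measure $\mu$ on $\{0,1\}^S$ is to multiply $\mu(\tau)$ by $\xi^\tau=\prod_i\xi_i^{\tau_i}$, with all $\xi_i>0$, and to normalize. The measure is \emph{strongly log-concave} if the polynomial $\sum_\tau\mu(\tau)\xi^\tau$ and all its non-zero partial derivatives are log-concave on the positive orthant.
\end{defn}

Borcea, Br\"and\'en and Liggett \cite{BBL} proved that the symmetric process ($q=1$) started from a product measure is negatively associated. They showed that the dynamics preserves the stability of the generating polynomial, and they observed that the asymmetric dynamics does not. Their method cannot be repaired for the step. Stability would make $N_t(0)$ a sum of independent Bernoulli variables, whereas for $q<1$ its fluctuations are not Gaussian \cite{TW}.

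The question whether negative correlations survive nevertheless is, as far as we know, due to Liggett; see his survey \cite{Lig} for this circle of problems. Br\"and\'en, Leander and Visontai \cite{BLV} also ask for negative dependence when $q\neq1$, in connection with the combinatorics of the stationary state. In that setting Schmid and Yang \cite{SY} recently proved negative correlations for an auxiliary measure on paths. At finite time we know of no proof that $\Cov(\eta_t(x),\eta_t(y))\leq0$, even for $q=0$.

\bigskip

Our main result answers the question for all $q$.

\begin{thm}\label{main}
Let $q\geq0$ and $t\geq0$, and let $S$ be a finite set of sites. In both cases {\rm(a)} and {\rm(b)}:
\begin{enumerate}
\item The variables $(\eta_t(x))_{x\in S}$ are negatively associated. They remain so after applying external fields and conditioning on some of them.
\item Their law is strongly log-concave. The laws of $\sum_{x\in S}\eta_t(x)$ and of each $N_t(x)$ are log-concave.
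\item The law $\nu$ of $(N_t(x))_{x\in S}$ satisfies the FKG lattice condition
$\nu(h\vee h')\,\nu(h\wedge h')\geq\nu(h)\,\nu(h')$.
\end{enumerate}
\end{thm}

In particular, the number of particles in any set obeys the Chernoff--Hoeffding bounds, uniformly in $t$.

The proof starts from the matrix Ansatz \cite{DEHP}. Matrices with $DE-qED=D+E$ enumerate alternative tableaux of a given shape \cite{CW1,Vie}, and Josuat-Verg\`es \cite{JV} used a bidiagonal pair with two parameters $\bar x,y$ to study the generalized Dumont--Foata polynomials. We take the $q$-analog of this pair with $y=1$ and stack many copies of it. The stack is a random surface whose boundary is the exclusion process. The second ingredient, Theorem~\ref{planar}, is a general statement about planar random surfaces.

Stacking of this kind is due to Borodin, Bufetov and Wheeler \cite{BBW}, and to Barraquand, Borodin, Corwin and Wheeler \cite{BBCW} on the half-line. They use Hall--Littlewood weights. The resulting ensemble of paths is not monotone in its boundary data, which is a known obstacle \cite{CD,ACH}. Bufetov, Mucciconi and Petrov \cite{BMP} showed that the higher spin weights of \cite{Bor} can be used instead. Our observation is that one choice of these weights makes the interactions planar and convex, so that the ensemble is monotone. A single layer of a similar form occurs in the stationary state \cite{ED,BLD}.

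\bigskip

Section~\ref{ansatz} sets up the matrix Ansatz at finite time, and Section~\ref{surface} interprets it as a random surface. Section~\ref{na} proves Theorem~\ref{main} on $\Z$, and Section~\ref{half} does so on the half-line. Section~\ref{fkg}, which is independent of the others, returns to the stationary state and to tableaux. It shows that the correlations there are positive when the current flows uphill.

\section{The matrix Ansatz at finite time}\label{ansatz}

We work in discrete time and pass to the limit later. Unless stated otherwise, we assume up to Section~\ref{half} that $q>0$, $q\neq1$ and $0<p<1/(1+q)$. The \emph{gate} $R_i$ acts on the sites $i$ and $i+1$. It turns $10$ into $01$ with probability $p$, turns $01$ into $10$ with probability $p'=qp$, and otherwise does nothing. Measures are column vectors, so a gate sends $\mu$ to $R_i\mu$.

At step $m=1,2,\dots$ we apply the gates $R_i$ for all $i\equiv m-1\pmod2$. From the step initial condition, only the gates with $|i|<m$ have an effect. Hence the first $M$ steps involve only $N=2M$ sites, which we renumber $1,\dots,N$.

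We label these sites by a word $\omega$ in two letters $P$ and $H$, and we let $g_\omega\in\{0,1\}^N$ be the configuration whose particles are at the letters $P$. A \emph{move} on a pair $(\omega,\mu)$ replaces a factor $PH$ in positions $i,i+1$ with $HP$, and replaces $\mu$ with $R_i\mu$. We start from $\omega=P^MH^M$ and $\mu=\delta_{g_\omega}$. The dynamics above is a sequence of moves, and after $m$ steps the word is $P^{M-m}(HP)^mH^{M-m}$.

Let $[n]=(1-q^n)/(1-q)$ and
\[
s=1-p-p',\quad \theta=\frac{s}{1-p},\quad \zeta=\frac{1-p}{1-p'},\quad
x_n=[n+1],\quad y_n=[n]+\theta q^n .
\]
Then $0<\theta<1$ and $0<\zeta\theta^2<1$.

\begin{defn}\label{defT}
For $\tau,\sigma\in\{0,1\}$, let $P(\tau,\sigma)$ and $H(\tau,\sigma)$ be the matrices indexed by $\{0,1,2,\dots\}$ whose only non-zero entries are
\[
P(\tau,\sigma)_{n,n+\tau-\sigma}=\begin{cases}x_n&\text{if }\tau=1,\\ y_n&\text{if }\tau=0,\end{cases}
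\qquad
H(\tau,\sigma)_{n,n+\tau-\sigma}=\begin{cases}\zeta^\tau x_n&\text{if }\sigma=0,\\ \zeta^\tau y_n&\text{if }\sigma=1.\end{cases}
\]
For $a\geq0$, let $\bra{W_a}=(1,a,a^2,\dots)$, and let $\ket V=(1,0,0,\dots)^*$. A \emph{layer} is the matrix indexed by $\{0,1\}^N$ with entries
\[
T^{(a)}_\omega(\tau,\sigma)=\bra{W_a}\,\omega_1(\tau_1,\sigma_1)\cdots\omega_N(\tau_N,\sigma_N)\,\ket V .
\]
\end{defn}

\begin{rem}
The matrices $D=P(1,0)+P(1,1)$ and $E=P(0,0)+P(0,1)$ satisfy $DE-qED=D+E$. At $q=1$ they are those of \cite{JV} with $y=1$ and $\bar x=\theta$. So $\sum_\sigma T^{(0)}_{P^N}(\tau,\sigma)$ enumerates the alternative tableaux of shape $\tau$, with a weight $\theta$ for each free row.
\end{rem}

At most one sequence of indices contributes to $T^{(a)}_\omega(\tau,\sigma)$, namely
\begin{equation}\label{gap}
n_i=\sum_{l>i}(\sigma_l-\tau_l),\qquad 0\leq i\leq N,
\end{equation}
and the entry vanishes unless all $n_i\geq0$. This condition is a partial order on configurations, so all layers are triangular for a common order.

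The next lemma is a case of the Yang--Baxter equation of \cite{Bor}. We check it directly.

\begin{lem}\label{ybe}
If $\omega'$ is obtained from $\omega$ by a move in positions $i,i+1$, then $R_iT^{(a)}_\omega=T^{(a)}_{\omega'}R_i$.
\end{lem}

\begin{proof}
Fix the index $n$ on the left of the two factors. Write $x,y,x_\pm,y_\pm$ for $x_n,y_n,x_{n\pm1},y_{n\pm1}$. Index the rows by $\tau_i\tau_{i+1}$ and the columns by $\sigma_i\sigma_{i+1}$, in the order $00,10,01,11$. The weights of $PH$ and of $HP$ are respectively
\[
A=\begin{pmatrix}
xy&yx_-&y^2&yy_-\\
xx_+&x^2&xy_+&xy\\
\zeta xy&\zeta yx_-&\zeta y^2&\zeta yy_-\\
\zeta xx_+&\zeta x^2&\zeta xy_+&\zeta xy
\end{pmatrix},\quad
A'=\begin{pmatrix}
xy&yy_-&xy&yy_-\\
\zeta xy_+&\zeta y^2&\zeta xy_+&\zeta y^2\\
x^2&yx_-&x^2&yx_-\\
\zeta xx_+&\zeta xy&\zeta xx_+&\zeta xy
\end{pmatrix}.
\]
The gate is $R=1\oplus\left(\begin{smallmatrix}1-p&p'\\ p&1-p'\end{smallmatrix}\right)\oplus1$. The index on the right of the two factors is constant on each block of this decomposition, and we discard the blocks where it is negative. In the remaining blocks, the middle index is negative only for $n=0$ and the entry $(01,10)$. There the formulas correctly give $0$, since $x_{-1}=0$.

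It remains to check that $RA=A'R$. For all $n\in\Z$ we have $x_n-y_n=pq^{n+1}/(1-p)$ and $x_{n+1}-y_n=q^{n+1}/(1-p)$. Hence
\begin{equation}\label{two}
x_n=(1-p)y_n+px_{n+1},\qquad y_{n+1}=p'y_n+(1-p')x_{n+1}.
\end{equation}
The four corner entries of $RA$ and $A'R$ agree. Since $\zeta(1-p')=1-p$, each of the eight other border entries reduces to one of the identities \eqref{two}, at $n$ or $n-1$. The same relation shows that the two off-diagonal central entries agree. For the two diagonal central entries, substitute
\[
py_+=(1-p')x-sy,\qquad p'x_-=(1-p)y-sx,
\]
which follow from \eqref{two}.
\end{proof}

\begin{prop}\label{perron}
Let $(\omega,\mu)$ be obtained from the initial pair by moves. As $K\to\infty$, the vector $(T^{(0)}_\omega)^K\delta_{g_\omega}$ converges to a positive multiple of $\mu$.
\end{prop}

\begin{proof}
The matrix $T=T^{(0)}_\omega$ preserves the number of particles, and we restrict it to configurations with $M$ particles. Its diagonal entry at $\tau$ is $(\zeta\theta^2)^k$, where $k$ is the number of particles of $\tau$ at letters $H$. As $T$ is triangular, $1$ is a simple eigenvalue and all the others lie in $(0,1)$. So $T^K$ converges to a projection onto the line of fixed vectors.

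For the initial pair, \eqref{gap} shows that $T\delta_{g_\omega}=\delta_{g_\omega}$. By Lemma~\ref{ybe}, the relation $T^{(0)}_\omega\mu=\mu$ is preserved by moves. Thus $\mu$ spans the line of fixed vectors. The limit is a positive multiple of $\mu$ because $T^K(g_\omega,g_\omega)=1$ for all $K$.
\end{proof}

\section{The interpretation as a random surface}\label{surface}

Log-concave sequences are non-negative and have no internal zeros.

\begin{defn}
Consider a finite triangulation of a closed disc. Give each edge $e$ an orientation $u\to v$ and a finitely supported log-concave function $\phi_e$ on $\Z$. The weight of an integer function $h$ on the vertices is
\[
w(h)=\prod_{e=(u\to v)}\phi_e\big(h(v)-h(u)\big).
\]
If $w$ is not identically zero, it defines a probability measure on the functions $h$ modulo constants. We call this measure a \emph{convex surface model}. We orient the boundary edges clockwise, and we call the variables $Y_e=h(v)-h(u)$ on these edges the \emph{boundary increments}. Their sum is $0$.
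\end{defn}

\begin{prop}\label{stack}
For $K\geq1$, the probability measure proportional to $(T^{(0)}_\omega)^K\delta_{g_\omega}$ is the law of $N$ consecutive boundary increments of a convex surface model.

This remains true if each layer has its own parameter $a\geq0$ and if external fields are applied between the layers.
\end{prop}

\begin{proof}
For $n\geq0$ let
\[
G(n)=\prod_{0\leq k<n}\frac{x_k}{y_k},\qquad U(n)=\frac{y_n}{G(n)},
\]
and let both functions vanish for $n<0$. We have
\[
\frac{G(n)}{G(n+1)}=1-(1-\theta)\frac{q^n}{[n+1]},\qquad
\frac{U(n+1)}{U(n)}=1+\theta q\,\frac{q^{n}}{[n+1]}.
\]
Since $q^n/[n+1]=1/(1+q^{-1}+\dots+q^{-n})$ is decreasing, both $G$ and $U$ are log-concave. The entries in Definition~\ref{defT} factor as
\begin{equation}\label{factor}
U(n)\,G(n+\tau)\ \text{ for }P,\qquad \zeta^\tau\,U(n)\,G(n+1-\sigma)\ \text{ for }H.
\end{equation}

Expand the product of layers as a sum over configurations $\tau^0,\dots,\tau^K$ with $\tau^K=g_\omega$. Consider the grid $\{0,\dots,N\}\times\{0,\dots,K\}$, with row $0$ on top, and put $h(i,j)=-\sum_{l>i}\tau^j_l$. By \eqref{gap}, the indices of the layer between rows $j$ and $j+1$ are $n_i=h(i,j)-h(i,j+1)$. By \eqref{factor}, the weight of $h$ is the product of the following factors.
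\begin{itemize}
\item For $j<K$, the horizontal increment $k=h(i,j)-h(i-1,j)$ lies in $\{0,1\}$. Its weight is $1$ if $\omega_i=P$ and $\zeta^k$ if $\omega_i=H$, times the external field. In row $K$ the increments are prescribed.
\item The vertical increment $n=h(i,j)-h(i,j+1)$ has weight $U(n)$ if $0<i<N$, and $a^nU(n)$ if $i=0$. It must be $0$ if $i=N$.
\item The square between columns $i-1,i$ and rows $j,j+1$ has weight
\begin{align*}
&G\big(h(i,j)-h(i-1,j+1)\big)&&\text{if }\omega_i=P,\\
&G\big(h(i-1,j)-h(i,j+1)+1\big)&&\text{if }\omega_i=H.
\end{align*}
\end{itemize}
Each square carries exactly one diagonal, so the edges triangulate a rectangle. All the factors are log-concave. They can be truncated to finite supports, because $0\leq n_i\leq N$. The increments along the top side are $\tau^0_1,\dots,\tau^0_N$.
\end{proof}

\section{Negative association}\label{na}

In this section we consider an arbitrary convex surface model.

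\begin{thm}\label{planar}
The boundary increments of a convex surface model are negatively associated.
\end{thm}

The proof needs two lemmas. The first is classical (see \cite{She}) and does not use planarity. A function on a set of vertices is \emph{feasible} if it has an extension of positive weight.

\begin{lem}\label{mono}
We have $w(h\vee h')\,w(h\wedge h')\geq w(h)\,w(h')$. If $g\leq g'$ are feasible on the same non-empty set, then the law of $h$ given $g$ is stochastically smaller than its law given $g'$. The support of each $Y_e$ is an interval.
\end{lem}

\begin{proof}
On each edge, the increments of $h\vee h'$ and $h\wedge h'$ lie between those of $h$ and $h'$, and they have the same sum. Log-concavity gives the inequality.

Let $\mathcal A$ be an increasing event. The four functions theorem \cite{AD} gives
$w(\mathcal A,g)\,w(\mathcal A^c,g')\leq w(\mathcal A,g')\,w(\mathcal A^c,g)$, where $w(\mathcal A,g)$ is the total weight of the extensions of $g$ in $\mathcal A$. This is the second claim.

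Finally, let $h,h'$ have positive weight, with values $(0,k)$ and $(0,k')$ at the ends of $e$, where $k<k'$. Then $(h+1)\wedge h'$ has positive weight and values $(0,k+1)$.
\end{proof}

The second lemma is the main step. As in disagreement percolation \cite{BM}, we reveal two samples together. Here we reveal them only along one interface, and we use the invariance of $w$ under adding a constant.

\begin{lem}\label{couple}
Let $e$ be a boundary edge such that $k$ and $k+1$ are in the support of $Y_e$. There is a coupling of $Y$, conditioned on $Y_e=k$, with a copy $Y'$, conditioned on $Y'_e=k+1$, such that $Y'_f\leq Y_f$ for all boundary edges $f\neq e$.
\end{lem}

\begin{proof}
Write $e=(u\to v)$. We construct $h$ and $h'$, starting from $h(u)=h'(u)=0$, $h(v)=k$ and $h'(v)=k+1$. We reveal vertices one at a time, in such a way that $h'-h\in\{0,1\}$ at each revealed vertex. We call this difference the \emph{color} of the vertex.

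Let $z$ be an unrevealed vertex. On the revealed set we have $h\leq h'\leq h+1$. By Lemma~\ref{mono}, the conditional laws of $h(z)$, $h'(z)$ and $h(z)+1$ are stochastically increasing in this order. To reveal $z$, we apply the quantile functions of the first two laws to the same fresh uniform variable. Then $h(z)\leq h'(z)\leq h(z)+1$. Each value is drawn from its own conditional law, so $h$ and $h'$ have the correct laws, even if the choice of $z$ depends on the past.

The ends of $e$ have different colors. Enter the triangle that contains $e$, and reveal its third vertex. Exactly one other side of this triangle has ends of different colors. Leave through this side, and repeat in the next triangle, revealing its third vertex if necessary. Each visited triangle has exactly two sides with ends of different colors, and we started on the boundary. So no triangle is visited twice, and the walk ends at a boundary edge $e^*\neq e$.

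Joining the midpoints of the crossed edges gives a simple arc, which cuts the disc into two parts $X_0\ni u$ and $X_1\ni v$. Along the walk, the end of color $1$ is always on the same side. Every revealed vertex is an end of a crossed edge, so the revealed vertices in $X_i$ have color $i$.

Every edge from $X_0$ to $X_1$ is crossed by the arc, so both its ends are revealed. Hence adding $\mathbf 1_{X_1}$ changes no increment on an edge with an unrevealed end. It therefore maps the conditional law of $h$ to the conditional law of $h'$. We complete the coupling by sampling the rest of $h$ and putting $h'=h+\mathbf 1_{X_1}$.

The only boundary increments that change are those on $e$ and $e^*$. As the increments sum to $0$, we have $Y'_{e^*}=Y_{e^*}-1$.
\end{proof}

Now we can prove Theorem~\ref{planar}, by the argument of Feder and Mihail \cite{FM}.

\begin{proof}
We use induction on the total size of the supports of the $\phi_e$. Let $F$ be an increasing function of $(Y_e)_{e\in I}$, and let $G$ be an increasing function of the other boundary increments. We may assume that $F$ is not almost surely constant.

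By Lemmas~\ref{mono} and~\ref{couple}, $\Ex(F\mid Y_e=k)$ is decreasing in $k$ for $e\notin I$, and $\Ex(G\mid Y_e=k)$ is decreasing in $k$ for $e\in I$. Hence
\[
\sum_{e\in I}\Cov(F,Y_e)=-\sum_{e\notin I}\Cov(F,Y_e)\geq0 .
\]
Up to a constant, each $Y_e$ is a sum of indicators of events $\{Y_e\geq k\}$. So there is such an event $\mathcal A$, with $e\in I$ and probability strictly between $0$ and $1$, for which $\Cov(F,\mathbf 1_{\mathcal A})\geq0$. We also have $\Cov(G,\mathbf 1_{\mathcal A})\leq0$. Now
\[
\Cov(F,G)=\Ex\,\Cov(F,G\mid\mathbf 1_{\mathcal A})
+\frac{\Cov(F,\mathbf 1_{\mathcal A})\,\Cov(G,\mathbf 1_{\mathcal A})}{\operatorname{Var}\mathbf 1_{\mathcal A}} .
\]
Conditioning on $\mathcal A$ or on its complement truncates $\phi_e$ to a smaller interval. So the first term is non-positive by induction, and the second is non-positive too.
\end{proof}

\begin{prop}\label{lor}
Let $S$ be a set of boundary edges $e$ with $\phi_e$ supported in $\{0,1\}$. The law $\mu$ of $(Y_e)_{e\in S}$ is strongly log-concave, and the law of $\sum_{e\in S}Y_e$ is log-concave.
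\end{prop}

\begin{proof}
We follow the treatment of flows in \cite{BLP}. Let $\mathcal L$ be the class of homogeneous polynomials $\sum c_\alpha z^\alpha$ such that $\sum c_\alpha z^\alpha/\alpha!$ is strongly log-concave, or equivalently Lorentzian \cite[Theorem 2.30]{BH}. A bivariate polynomial is in $\mathcal L$ exactly when its coefficients are log-concave, and $\mathcal L$ is closed under products \cite{BH}. It is closed under identifying two variables \cite{BLP}. It is also closed under extracting the coefficient of a power of one variable, which amounts to differentiating and setting this variable to $0$.

Attach a variable to each triangle, and a separate variable to the outer side of each boundary edge. Let $[a_e,b_e]$ contain the support of $\phi_e$, with $[a_e,b_e]=[0,1]$ for $e\in S$. Take the product over all edges of $\sum_k\phi_e(k)z_{\rm left}^{k-a_e}z_{\rm right}^{b_e-k}$. Up to a constant, the exponent of the variable of a triangle is the sum of the increments around it. Extract the coefficients for which all these sums vanish, and identify the boundary variables outside $S$. After multiplying by a power of the resulting variable $z$, we get
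\[
\sum_\tau\mu(\tau)\,\xi^\tau z^{m-|\tau|}\in\mathcal L\qquad\text{for all large }m .
\]
Identifying all the $\xi_e$ gives the second claim. Putting $z=m$ in the normalized polynomial shows that $\sum_\tau\mu(\tau)\xi^\tau\,m!/\big((m-|\tau|)!\,m^{|\tau|}\big)$ is strongly log-concave. The first claim follows as $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} in case {\rm(a)}]
The top row of the model in Proposition~\ref{stack} has the three properties. Negative association is Theorem~\ref{planar}, which still applies with external fields, since they only modify the weights of the top edges. Property (2) is Proposition~\ref{lor}. Property (3) follows from Lemma~\ref{mono}, because $-h(i,0)$ counts the particles to the right of $i$, and the lattice condition passes to marginals \cite{AD}.

These properties are preserved under convergence in law. By Proposition~\ref{perron} they hold for the discrete-time process after $M$ steps. Its law is polynomial in $p$ and $q$, so they hold for $q=0$ and $q=1$ as well.

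Now take $p=2t/M$ and let $M\to\infty$. A gate amounts to attempting a right jump with probability $p$ or a left jump with probability $qp$, and each bond is used at every second step. The attempts converge to independent Poisson processes of rates $1$ and $q$ on $[0,t]$. So the joint law of finitely many occupation variables and particle counts converges to that of the PASEP at time $t$; see \cite{Agg}.

Finally, conditioning on values of positive probability is a limit of external fields.
\end{proof}

\begin{rem}
The proof applies to any sequence of moves. In other words, the three properties hold along every down-right path for the stochastic six-vertex model with step boundary data, whenever $p+p'\leq1$.
\end{rem}

\section{The matrix Ansatz for the half-line}\label{half}

By continuity we assume $0<\rho<1$, and we put $a=(1-\rho)/\rho$. The \emph{boundary gate} acts on site $1$. In the basis $0,1$ it is
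\[
B=\begin{pmatrix}1-u&v\\ u&1-v\end{pmatrix},\qquad u=\frac{p\rho}{1-p'},\quad v=\frac{p'(1-\rho)}{1-p}.
\]
We run the dynamics of Section~\ref{ansatz} on the positive sites, with $B$ in place of $R_0$. The first $M$ steps involve $N=M$ sites. We start from the word $H^N$ and the empty configuration. We allow one more move, which replaces an initial letter $H$ with $P$ and $\mu$ with $B\mu$. The dynamics is again a sequence of moves.

\begin{lem}\label{refl}
Let $b>0$. Let $C,C'$ be $2\times2$ matrices acting on site $1$, such that for some scalars $\lambda,\lambda'$,
\begin{align*}
C\binom b\zeta&=\lambda\binom b1,& C\binom{bq}\zeta&=\lambda'\binom{bq}\zeta,\\
(1,b)\,C'&=\lambda\,(1,b),& (1,bq)\,C'&=\lambda'\,(\zeta,bq).
\end{align*}
Then $C\,T^{(b)}_{H\omega}=T^{(b)}_{P\omega}\,C'$ for every word $\omega$.
\end{lem}

\begin{proof}
We have $(1-q)x_n=1-q^{n+1}$ and $(1-q)y_n=1-q^{n+1}/\zeta$. Consider the coordinates of index $m$ of $\bra{W_b}H(\tau,\sigma)$ and $\bra{W_b}P(\tau,\sigma)$, as matrices indexed by $(\tau,\sigma)$. After multiplication by $(1-q)b^{1-m}$, they are respectively
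\[
\binom b\zeta(1,b)-\frac{q^m}\zeta\binom{bq}\zeta(\zeta,bq)
\quad\text{and}\quad
\binom b1(1,b)-\frac{q^m}\zeta\binom{bq}\zeta(1,bq).
\]
By the hypotheses, $C$ times the first equals the second times $C'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} in case {\rm(b)}]
Let $\kappa=(a+\zeta)/(a+1)$. We have
\[
\zeta v=aqu,\qquad 1-\kappa=(1-q)u,\qquad \kappa-\zeta=a(1-q)u .
\]
Let $\Lambda$ be the diagonal matrix with entries $\zeta^{|\tau|}$, and let
\[
B'=\begin{pmatrix}\zeta(1-v)&\zeta v\\ u&1-u\end{pmatrix},\qquad
B''=\begin{pmatrix}\zeta(1-u)&\zeta^2v\\ u&\zeta(1-v)\end{pmatrix}=\zeta\Lambda^{-1}B\Lambda .
\]
The three identities above show that Lemma~\ref{refl} applies to
\[
(b,C,C',\lambda,\lambda')=(a,B,B',\kappa,1)\quad\text{and}\quad(\zeta,B',B'',\zeta,\kappa).
\]
For a word $\omega$ with $k$ letters $P$, define $\mathcal T_\omega=\zeta^k\,T^{(a)}_\omega T^{(\zeta)}_\omega\Lambda^{-1}$. Then $B\,\mathcal T_{H\omega}=\mathcal T_{P\omega}B$. Since $\Lambda$ commutes with $R_i$, Lemma~\ref{ybe} holds for $\mathcal T$ too. By \eqref{gap}, the empty configuration is fixed by $\mathcal T_{H^N}$. Hence $\mathcal T_\omega\mu=\mu$ after any sequence of moves.

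The matrix $\mathcal T_\omega$ is triangular. Its diagonal entry at $\tau$ is $(\zeta\theta^2)^l$, where $l$ is the number of sites at which $\tau$ differs from $g_\omega$. As in Proposition~\ref{perron}, $\mathcal T_\omega^K\delta_{g_\omega}$ converges to a positive multiple of $\mu$. By Proposition~\ref{stack}, this vector is given by the top row of a convex surface model with $2K$ layers.

We conclude as in case (a). In the continuous limit the boundary rates are the required ones, because $u/p\to\rho$ and $v/p\to q(1-\rho)$.
\end{proof}

\section{Positive association and alternative tableaux}\label{fkg}

We now consider $N\geq2$ sites and $0\leq q<1$. Particles enter and leave at rates $\alpha>0$ and $\gamma\geq0$ on the left. They leave and enter at rates $\beta>0$ and $\delta\geq0$ on the right. We can write
\[
\alpha=\frac{1-q}{(1+a)(1-c)},\quad \gamma=ac\,\alpha,\quad
\beta=\frac{1-q}{(1+b)(1-d)},\quad \delta=bd\,\beta,
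\]
with $a,b\geq0$ and $0\leq c,d<1$. The reservoirs have densities $1/(1+a)$ and $b/(1+b)$. A state is a word in $D$ (particle) and $E$ (hole). Its stationary weight is a generating function of staircase tableaux \cite{CW2}, and of alternative tableaux if $\gamma=\delta=0$ \cite{CW1,Vie}.

\begin{thm}\label{uphill}
If $ab\geq1\geq abcd\,q^{N-1}$, the stationary distribution on $\{0,1\}^N$ satisfies the FKG lattice condition. Hence any two increasing functions are positively correlated \cite{FKG}.
\end{thm}

The first inequality says that the right reservoir is at least as dense as the left one. The second says that the current to the right is non-negative. For alternative tableaux the hypothesis is $\alpha+\beta\leq1-q$. By continuity we assume $q,c,d>0$ in the proof.

For $k\geq0$, let
\[
Q_{k,z}(x)=(1+x)(1-acdq^kx)+z(1+cx)(ax-1).
\]
Call a polynomial $S$ of degree at most $2$ \emph{admissible} if its coefficients are non-negative, the coefficient of $x$ is positive, and $S(-1)\leq0$. Expanding shows that $Q_{k,z}$ is admissible for $dq^k\leq z\leq1$.

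We define polynomials $f_w$, starting from $f_\emptyset=1$. If $w$ has length $k$, then $f_{wE}$ and $f_{wD}$ are the images of $f_w$ under the linear maps
\begin{equation}\label{maps}
x^n\mapsto x^{n-1}Q_{k,q^n}\qquad\text{and}\qquad x^n\mapsto x^nQ_{k,dq^n}.
\end{equation}
The polynomial $Q_{k,1}$ has no constant term, and $Q_{k,dq^k}$ has degree $1$. So $f_w$ is a non-zero polynomial of degree at most $k$, with non-negative coefficients.

\begin{lem}
The stationary probability of $w$ is proportional to $f_w(b)$.
\end{lem}

\begin{proof}
For $w$ of length $k$, consider the power series
\[
F_w=f_w\prod_{j\geq0}\frac{1-acdq^{k+j}x}{1-aq^jx}.
\]
Let $\Sigma F(x)=(1+cx)F(qx)$, so that $\Sigma x=qx\Sigma$. Then $F_{wE}=\mathbf EF_w$ and $F_{wD}=\mathbf DF_w$, where $\mathbf E=1+x^{-1}(1-\Sigma)$ and $\mathbf D=1+x-d\,\Sigma$. These operators are the matrices of \cite{ED} written on power series. We have
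\begin{gather*}
\mathbf{ED}-q\mathbf{DE}=(1-q)(\mathbf D+\mathbf E),\qquad \mathbf D-dx\mathbf E=(1-d)(1+x),\\
F_E-acF_D=(1+a)(1-c)F_\emptyset .
\end{gather*}
Apply these relations to words of length $N$, divide by the infinite product, and put $x=b$. With $J=(1-q)(1-abcdq^{N-1})$, the values at $b$ satisfy
\begin{gather*}
f_{uDEv}-qf_{uEDv}=J(f_{uDv}+f_{uEv}),\\
\alpha f_{Ev}-\gamma f_{Dv}=Jf_v,\qquad \beta f_{uD}-\delta f_{uE}=Jf_u .
\end{gather*}
These are the relations of the matrix Ansatz, which imply stationarity \cite{DEHP,CW2}. They also show that the current has the sign of $J$.
\end{proof}

We view a positive sequence $r$ as the linear form with $r(x^n)=r_n$. We write $r\preceq r'$ if $r'_n/r_n$ is weakly increasing.

\begin{lem}\label{quad}
Let $S_1,\dots,S_4$ be admissible.
\begin{enumerate}
\item If $r\preceq r'$, then $r(xS_2)/r(S_1)\leq r'(xS_2)/r'(S_1)$.
\item Let $r$ be log-convex, with all ratios $r_{n+1}/r_n$ in a compact interval $I$ of positive reals. If $S_1S_4\geq S_2S_3$ on $I$, then $r(S_1)\,r(x^2S_4)\geq r(xS_2)\,r(xS_3)$.
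\end{enumerate}
\end{lem}

\begin{proof}
The $2\times4$ matrix of the coefficients of $S_1$ and $xS_2$ has non-negative minors. So (1) follows from the Cauchy--Binet formula.

For (2), let $t=r(xS_2)/r(S_1)$. Comparing $r$ with geometric sequences by (1), we find $\vartheta\in I$ with $t=\vartheta S_2(\vartheta)/S_1(\vartheta)$. If $xS_2=tS_1$, we choose $\vartheta=r_1/r_0$. Let $t'=\vartheta S_4(\vartheta)/S_3(\vartheta)$, so that $t'\geq t$, and write
\[
xS_2-tS_1=(x-\vartheta)\sum_{j=0}^2A_jx^j,\qquad xS_4-t'S_3=(x-\vartheta)\sum_{j=0}^2A'_jx^j .
\]
The extreme coefficients and the values at $-1$ give $A_0,A_2\geq0$ and $A_1\geq A_0+A_2$. The same holds for $A'$.

Let $g_j=r_{j+1}-\vartheta r_j$. By log-convexity, $g_j\geq0$ implies $g_{j+1}\geq0$. We have $\sum A_jg_j=0$, and we claim that $\sum A'_jg_{j+1}\geq0$. This is clear if $g_1\geq0$, which includes the case $xS_2=tS_1$. Otherwise $g_0,g_1<0$ and $A_1>0$. Then $A_2g_2\geq A_1|g_1|$, so $g_2\geq|g_1|$ and $g_3\geq0$. The claim follows, since $A'_1\geq A'_0$.

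The claim says that $r(x^2S_4)\geq t'\,r(xS_3)$, and this is at least $t\,r(xS_3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uphill}]
Let $\mathcal C_k$ be the set of positive log-convex sequences $(r_0,\dots,r_k)$ with ratios in $I_k=[1/a,\,1/(acdq^{k-1})]$. The hypothesis says that $(b^n)\in\mathcal C_N$. For $r\in\mathcal C_{k+1}$, the transposes of the maps \eqref{maps} give
\[
(Er)_n=r(x^{n-1}Q_{k,q^n}),\qquad (Dr)_n=r(x^nQ_{k,dq^n}),\qquad 0\leq n\leq k .
\]
When we apply Lemma~\ref{quad} to shifts of $r$, we extend $r$ by repeating its extreme ratios. The added terms have coefficient $0$ in these formulas.

Both summands of $Q_{k,z}$ are non-negative on $I_{k+1}$. Hence $Q_{k,z}Q_{k,zq\epsilon}\geq Q_{k,z\epsilon}Q_{k,zq}$ on this interval, for $0\leq\epsilon\leq1$. By Lemma~\ref{quad}(2) with $\epsilon=q$, the sequences $Er$ and $Dr$ are log-convex. With $\epsilon=d$ we get $Er\preceq Dr$.

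By Lemma~\ref{quad}(1), the ratios of $Er$ and $Dr$ lie between the values of $xQ_{k,qz}/Q_{k,z}$ at the ends of $I_{k+1}$. These values are the ends of $I_k$. So $D$ and $E$ map $\mathcal C_{k+1}$ into $\mathcal C_k$. By Lemma~\ref{quad}(1) again, they preserve $\preceq$.

Fix words $u,v,v'$ of total length $N-2$. Let $r$ and $r'$ be the images of $(b^n)$ under the products $vEv'$ and $vDv'$, so that $r\preceq r'$. The sequences
\[
\varphi_n=(Dr)_n/(Er)_n,\qquad \psi_n=(Er')_n/(Er)_n
\]
are weakly increasing, and $(Dr')_n\geq\varphi_n\psi_n(Er)_n$ by Lemma~\ref{quad}(1). Let $m_n=(Er)_n\,[x^n]f_u\geq0$. Chebyshev's sum inequality gives
\begin{align*}
f_{uDvEv'}(b)\,f_{uEvDv'}(b)&=\sum m_n\varphi_n\sum m_n\psi_n\\
&\leq\sum m_n\sum m_n\varphi_n\psi_n\leq f_{uEvEv'}(b)\,f_{uDvDv'}(b).
\end{align*}
For a strictly positive measure, these two-site inequalities imply the lattice condition.
\end{proof}

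\section*{Conclusion}

The matrices that count alternative tableaux also describe the exclusion process at finite time. With the factorization \eqref{factor}, they turn it into the boundary of a planar convex surface model, and negative association follows from planarity.

We do not know whether Theorem~\ref{main} extends to product initial data with a downward jump in density, or to arbitrary boundary rates on the half-line. By Theorem~\ref{planar}, negative association would follow from a convex surface model for these processes.

\end{document}
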